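\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\TV}{\operatorname{dist}_{\rm TV}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Learning well-conditioned log-concave distributions\\ via polynomial density surrogates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
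We determine how many samples are needed to learn, in total variation, a distribution on $\R^d$ with density $e^{-V}$ and $I\preceq\nabla^2V\preceq\kappa I$. For fixed $\kappa>1$ and fixed small error the answer is $d^{\Theta(\sqrt d)}$, which is neither polynomial nor exponential in the dimension. For $1<\kappa\le2$ we obtain the sample complexity jointly in $d$, $\kappa$ and the error $\eps$, up to an absolute constant factor in the exponent. It is governed by the dimension of the space of polynomials of degree $\lceil(\kappa-1)\sqrt d/\eps\rceil$. The upper bound is attained in time polynomial in the sample size. The algorithm fits polynomial surrogates to the square roots of the conditional densities by convex optimization and returns their exact Knothe--Rosenblatt transport. The lower bound holds for all estimators.
\end{abstract}

\section{Introduction}

Learning a high-dimensional distribution $\pi$ from independent samples, in a form that allows drawing new ones, is the basic task of generative modelling. In this paper we study it for the class $\cP_{d,\kappa}$ of probability measures on $\R^d$ with a density $e^{-V}$ such that
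\begin{equation}\label{eq:class}
  V-\tfrac12|\cdot|^2\quad\text{and}\quad\tfrac\kappa2|\cdot|^2-V\quad\text{are convex}.
\end{equation}
For $V\in C^2$ this means $I\preceq\nabla^2V\preceq\kappa I$. These \emph{well-conditioned} distributions are the standard benchmark in the theory of sampling~\cite{Chewi}. Our aim is to determine the sample complexity $n^*(d,\kappa,\eps)$, the least $n$ for which some estimator $\hat\pi$ based on $n$ samples satisfies
\[
  \sup_{\pi\in\cP_{d,\kappa}}\E\,\TV(\pi,\hat\pi)\le\eps .
\]

If $V$ and its gradient can be queried, the class is known to be tractable. Sampling has polynomial cost~\cite{Chewi}, and for $\kappa=2$ and constant error even $d^{o(1)}$ queries suffice~\cite{OpenAI}. Much less is known if only samples are given. One may ignore smoothness and use log-concave density estimation~\cite{KS,DKS,KDR}. One may also ignore convexity and use nonparametric guarantees for transport maps~\cite{WM}, diffusion models~\cite{OAS} or Lipschitz scores~\cite{WWY}. Either way, the available bounds require a sample size at least exponential in $d$. The minimax lower bounds for smooth classes concern fixed $d$ and $n\to\infty$, and do not decide what happens at fixed accuracy as $d$ grows. In that regime the best lower bound known to us is the polynomial one for Gaussians. To our knowledge it was therefore open, already for $\kappa=2$ and constant $\eps$, whether $n^*$ is polynomial in $d$, exponential in $d$, or in between. We show that it lies in between and identify its order.

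Our starting point is the method of Westermann and Zech~\cite{WZ}; see also~\cite{CD,CDZ}. They approximate the \emph{square root} of a density in a linear space of polynomials, square the result, and compute the \emph{exact} Knothe--Rosenblatt (KR) transport of this surrogate. Thus the Hellinger error becomes an $L^2$ error and no nonconvex problem has to be solved. They work with point evaluations of the density. We apply the idea to each conditional density separately and work with samples. Convex fitting of sums of squares to data appears in~\cite{MBR}, and together with KR maps in~\cite{ZZCS}. Our analysis of the fit follows the theory of $\rho$-estimators~\cite{BB}.

Two further lines of work are close to ours. First, sample sizes of the form $d^{O(\sqrt d)}$ occur in learning convex sets under the Gaussian measure~\cite{KOS} and Gaussians truncated to convex sets of constant measure~\cite{KTZ}. These results rely on a Gaussian reference measure, whereas a member of $\cP_{d,2}$ can be almost singular to every Gaussian. Second, polynomial approximation under log-concave measures was studied by Bizeul and Klartag~\cite{BK}. As reported in~\cite[Appendix~A]{LMV}, they have announced Gaussian rates for strongly log-concave measures. Lemmas~\ref{lma:decay} and~\ref{lma:first} below are statements of this kind, and we claim no priority for them. We include proofs, based on a monotonicity argument of Klartag and Putterman~\cite{KP}.

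\paragraph{Contributions}
We prove that $n^*(d,\kappa,\eps)=d^{\Theta(\sqrt d)}$ for all fixed $\kappa>1$ and small $\eps$. For $\kappa\le2$ our upper and lower bounds \emph{match for all dimensions and all small errors}, up to an absolute constant factor in the exponent. In particular, polynomially many samples suffice exactly when $\kappa=1+O(d^{-1/2})$.

The upper bound is \emph{algorithmic}. It rests on a dimension-free \emph{second-order} approximation theorem, and on the observation that the squared Hessians of all $d$ square-root conditional densities sum to $O(d)$. Degree $K$ then leaves a total squared error $O(d/K^2)$, which explains the scale $\sqrt d$.

The lower bound is \emph{information-theoretic}. It perturbs the Gaussian potential by a random field, which is modified on an exponentially small set so that~\eqref{eq:class} holds everywhere.

\paragraph{Outline}
Section~\ref{sec:main} describes the algorithm and states the results. Section~\ref{sec:upper} proves the upper bound and Section~\ref{sec:lower} the lower bound. Two auxiliary proofs are given in the appendix.

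\paragraph{Notation}
Throughout, $a:=\kappa-1$, and $c,C$ are positive absolute constants unless stated otherwise. We write $|\cdot|$ for the Euclidean norm of vectors and the Hilbert--Schmidt norm of matrices, and $\TV(\pi,\pi'):=\sup_E|\pi(E)-\pi'(E)|$. The standard Gaussian measure is $\gamma$, and $\mu$ is the uniform measure on $(0,1)^d$. The polynomials of total degree at most $K$ form the space $\Pi_K$, whose dimension on $\R^d$ is
\[
  D_K:=\binom{d+K}{K}.
\]
Factoring monomials shows $D_{K+K'}\le D_KD_{K'}$. The Hermite functions $(h_l)_{l\ge0}$ are the orthonormal basis of $L^2(\R)$ with $-h_l''+u^2h_l=(2l+1)h_l$.

We use two classical facts~\cite{BL}. The bound $\nabla^2U\succeq I$ on the potential of a measure $e^{-U}$ passes to its marginals, and becomes $\nabla^2U_t\succeq(1+t)^{-1}I$ after convolution with $N(0,tI)$. Moreover, the Brascamp--Lieb inequality $\Var f\le\E\langle(\nabla^2U)^{-1}\nabla f,\nabla f\rangle$ holds under $e^{-U}$.

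\section{Main ideas and results}\label{sec:main}

\subsection{Knothe--Rosenblatt map of conditional surrogates}

For $X\sim\pi$ let $\pi_j$ be the law of $(X_1,\dots,X_j)$. Let $p_j(u|x)$ be the conditional density of $X_j$ at $u\in\R$ given $(X_1,\dots,X_{j-1})=x$, and set
\[
  \psi_j(x,u):=\sqrt{p_j(u|x)},\qquad \|g\|_j^2:=\int\!\!\int g(x,u)^2\dd u\dd\pi_{j-1}(x).
\]
For $j=1$ the variable $x$ is absent. Given positive conditional densities $q_1,\dots,q_d$, the functions
\begin{equation}\label{eq:KR}
  S_j(x_1,\dots,x_j):=\int_{-\infty}^{x_j}q_j(u|x_1,\dots,x_{j-1})\dd u
\end{equation}
define a monotone triangular bijection $S:\R^d\to(0,1)^d$. Its inverse is the KR map that pushes $\mu$ forward to the measure $q$ with density $\prod_jq_j$. The errors of the factors add up in squares.

\begin{lemma}\label{lma:chain}
It holds $\TV(\pi,q)\le11\big(\sum_{j=1}^d\|\psi_j-\sqrt{q_j}\|_j^2\big)^{1/2}$.
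\end{lemma}

Inequalities of this type are known, see~\cite{Jayram}; a short proof is in Appendix~\ref{app:chain}. Note that every error on the right is measured under a marginal of the \emph{target}. No reference measure close to $\pi$ is needed.

\subsection{Approximating the square roots}

We approximate $\psi_j$ in the linear space
\[
  \cA_j:=\operatorname{span}\{P(x)h_l(u)\,:\,P\in\Pi_K,\ 0\le l<J\}.
\]
The analytic tool is the following estimate, proved in Section~\ref{sec:jackson}. Its constant does not depend on the dimension.

\begin{theorem}\label{thm:jackson}
Let $\nu\in\cP_{d,\kappa}$ have a $C^2$ potential, and let $f\in C^2(\R^d)$ be bounded together with its first and second derivatives. Then for $K\ge8$
\[
  \min_{P\in\Pi_K}\|f-P\|_{L^2(\nu)}\le C\Big(\frac{\|\nabla^2f\|_{L^2(\nu)}}{K}+\frac{\kappa\|\nabla f\|_{L^2(\nu)}}{K^{3/2}}\Big).
\]
\end{theorem}

In Section~\ref{sec:regularity} we combine it with a telescoping bound on the Hessians of the $\psi_j$.

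\begin{proposition}\label{prop:approx}
Let $\pi\in\cP_{d,\kappa}$ have a $C^2$ potential, and let $g_j$ be the $\|\cdot\|_j$-orthogonal projection of $\psi_j$ onto $\cA_j$. If $K\ge\max\{8,a\}$, then
\[
  \sum_{j=1}^d\|\psi_j-g_j\|_j^2\le C\,\frac{a^2d}{K^2}+\frac{\kappa d+\E|X|^2}{J}.
\]
\end{proposition}

\begin{remark}
A first-order approximation theorem would only give $d/K$ in place of $d/K^2$. The degree would then be proportional to $d$, and $D_K$ would be exponentially large.
\end{remark}

\subsection{Constructing surrogates from samples}

Samples do not provide values of $\psi_j$, so least squares is not available. We instead maximize a likelihood over sums of squares of elements of $\cA_j$. For a basis $\varphi$ of $\Pi_K$, written as a vector, and a positive semidefinite matrix $A$, set
\[
  \Phi(x,u):=\varphi(x)\otimes(h_l(u))_{l<J},\qquad F_A:=\Phi^\top A\Phi,\qquad m_A(x):=\int F_A(x,u)\dd u .
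\]
By orthonormality $m_A=\varphi^\top\bar A\varphi$, where $\bar A\succeq0$ is the partial trace of $A$ over the Hermite index. In particular $\tr\bar A=\tr A$. We normalize only after the fit, so that the objective $\ell$ below is concave.

\begin{algorithm}[H]
\caption{Surrogate of one conditional density\\
\emph{Input:} points $(x^i,u^i)\in\R^{j-1}\times\R$ for $i\le2n$, integers $K,J$, tolerance $\eta\in(0,1)$\\
\emph{Output:} positive conditional density $q_j$}\label{alg:cond}
\begin{algorithmic}[1]
\State choose $\varphi$ orthonormal for the empirical measure of $x^{n+1},\dots,x^{2n}$
\State $\Omega:=\{x:|\varphi(x)|^2\le D_K/\eta\}$, \quad $\cK:=\{A\succeq0:\tr A\le1/\eta\}$
\State $\ell(A):=\frac1n\sum_{i=1}^n\mathbf 1_\Omega(x^i)\big(\log F_A(x^i,u^i)-m_A(x^i)\big)$
\State find a positive definite $\hat A\in\cK$ with $\ell(\hat A)\ge\sup_\cK\ell-\eta$\label{line:opt}
\State \Return $q_j(u|x):=F_{\hat A}(x,u)/m_{\hat A}(x)$
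\end{algorithmic}
\end{algorithm}

The first step is almost surely possible if $n\ge D_K$ and the points are drawn from a density. Since $\Pi_K$ contains the constants and $h_0>0$, the vector $\Phi$ never vanishes, and so $q_j>0$. The following bound is proved in Section~\ref{sec:fit}.

\begin{proposition}\label{prop:fit}
Let the input of Algorithm~\ref{alg:cond} be independent with law $\pi_j$, and let $n\ge(D_KJ/\eta^3)^2$. Then
\[
  \E\|\psi_j-\sqrt{q_j}\|_j^2\le C\big(\|\psi_j-g_j\|_j^2+\eta\big).
\]
\end{proposition}

\subsection{Main results}

The complete method centers the data at one sample point and treats the coordinates one at a time.

\begin{algorithm}[H]
\caption{Transport from samples\\
\emph{Input:} $X^0,\dots,X^{2n}\in\R^d$, integers $K,J$, tolerance $\eta$\\
\emph{Output:} monotone triangular map $T:(0,1)^d\to\R^d$}\label{alg:main}
\begin{algorithmic}[1]
\For{$j=1,\dots,d$}
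\State compute $q_j$ by Algorithm~\ref{alg:cond} from the first $j$ coordinates of $(X^i-X^0)_{i=1}^{2n}$
\EndFor
\State \Return $T:=X^0+S^{-1}$ with $S$ as in~\eqref{eq:KR}
\end{algorithmic}
\end{algorithm}

We count operations on real numbers, including evaluations of elementary functions. In both theorems below,
\begin{equation}\label{eq:k}
  k:=\Big\lceil\frac{(\kappa-1)\sqrt d}{\eps}\Big\rceil .
\end{equation}

\begin{theorem}\label{thm:upper}
Let $d\ge1$, $\kappa>1$ and $0<\eps\le\frac12$. For suitable parameters, Algorithm~\ref{alg:main} uses at most $(D_k/\eps)^C$ samples and operations, and
\[
  \E\,\TV(\pi,T_\sharp\mu)\le\eps\qquad\text{for all }\pi\in\cP_{d,\kappa}.
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
There are absolute constants $c,\eps_0>0$ such that for all $d\ge1$, $1<\kappa\le2$ and $0<\eps\le\eps_0$,
\[
  n^*(d,\kappa,\eps)\ge(D_k/\eps)^c .
\]
\end{theorem}

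The class grows with $\kappa$, and $\log D_k\asymp\min\{d,k\}\log(1+\max\{d,k\}/\min\{d,k\})$. The two theorems therefore give the following.

\begin{corollary}\label{cor:main}
Let $0<\eps\le\eps_0$.
\begin{enumerate}
\item For fixed $\kappa>1$ and $\eps$, it holds $n^*(d,\kappa,\eps)=d^{\Theta(\sqrt d)}$ as $d\to\infty$.
\item With absolute constants in the exponents, $n^*(d,2,\eps)=d^{\Theta(\sqrt d/\eps)}$ if $\eps\ge d^{-1/4}$, and $n^*(d,2,\eps)=(\eps\sqrt d)^{-\Theta(d)}$ if $\eps\le1/(2\sqrt d)$.
\item For fixed $\eps$ and $\kappa=\kappa(d)>1$, the sample complexity is polynomially bounded in $d$ if and only if $\kappa-1=O(d^{-1/2})$.
\end{enumerate}
\end{corollary}

\section{Proof of the upper bound}\label{sec:upper}

\subsection{Polynomial approximation (proof of Theorem~\ref{thm:jackson})}\label{sec:jackson}

Let $\nu=e^{-U}$ with $U\in C^2$ and $\nabla^2U\succeq I$. Let $Y_0\sim\nu$ and $Y_t:=Y_0+B_t$, where $B$ is an independent Brownian motion. Denote the law of $Y_t$ by $\nu_t=e^{-U_t}$, and put
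\[
  f_t(y):=\E[f(Y_0)\mid Y_t=y].
\]
Norms without a subscript refer to $L^2(\nu)$. The conditional law of $Y_0$ given $Y_t=y$ has the potential $U+|\cdot-y|^2/(2t)$. Hence
\begin{equation}\label{eq:poincare}
  \Var\big(f(Y_0)\mid Y_t\big)\le t\,\E\big[|\nabla f(Y_0)|^2\mid Y_t\big].
\end{equation}

\begin{lemma}\label{lma:decay}
If $r\in L^2(\nu)$ is orthogonal to $\Pi_K$, then $\|r_t\|_{L^2(\nu_t)}^2\le(1+t)^{-(K+1)}\|r\|^2$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Polynomials are dense in $L^2(\nu)$, since $\nu$ has Gaussian tails. We may thus assume that $r\ne0$ is a polynomial. Set $N(t):=\int r_t^2\dd\nu_t$, which is positive since Gaussian convolution is injective, and $E(t):=\int|\nabla r_t|^2\dd\nu_t$. For $t>0$, all derivatives of $r_t$ and $U_t$ are polynomials in $y$, $1/t$ and the conditional moments of $Y_0$. They grow at most polynomially in $y$, locally uniformly in $t$. This justifies the differentiations and integrations by parts below.

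\textbf{Step 1: Monotonicity.} Let $L:=\Delta-\nabla U_t\cdot\nabla$ and $\mathcal D:=\partial_t+\frac12\nabla U_t\cdot\nabla$. Both $e^{-U_t}$ and $r_te^{-U_t}$ solve the heat equation $\partial_t=\frac12\Delta$. Consequently $\frac{\mathrm d}{\mathrm dt}\int F\dd\nu_t=\int\mathcal DF\dd\nu_t$ for smooth $F$ of polynomial growth, and
\[
  \mathcal Dr_t=\tfrac12Lr_t,\qquad \mathcal D\nabla r_t=\tfrac12\nabla Lr_t-\tfrac12\nabla^2U_t\nabla r_t .
\]
It follows that $N'=-E$ and
\[
  E'=-\int(Lr_t)^2\dd\nu_t-\int\langle\nabla^2U_t\nabla r_t,\nabla r_t\rangle\dd\nu_t\le-\frac{E^2}N-\frac E{1+t},
\]
where we applied the Cauchy--Schwarz inequality to $E=-\int r_tLr_t\dd\nu_t$. Hence $R:=(1+t)E/N$ is nonincreasing, and $(\log N)'=-R/(1+t)$.

\textbf{Step 2: Decay at infinity.} In this step constants may depend on $\nu$, $r$ and $K$. With $\rho:=t^{-1/2}$, the substitution $y=\sqrt t\,w$ gives
\[
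  N(t)=\int\frac{M_r(w)^2}{M_1(w)}\dd\gamma(w),\qquad M_r(w):=\int r(x)e^{\rho\langle w,x\rangle-\rho^2|x|^2/2}\dd\nu(x).
\]
Expand the exponential in $\rho$ up to order $K$. The Taylor polynomial lies in $\Pi_K$ as a function of $x$, so it does not contribute to $M_r$. For $\rho\le\frac18$ the remainder is at most
\[
  C\rho^{K+1}(1+|w|+|x|)^{2K+2}e^{(|w|^2+|x|^2)/16}.
\]
Thus $|M_r(w)|\le C\rho^{K+1}e^{|w|^2/8}$. Jensen's inequality gives $1/M_1(w)\le Ce^{C|w|}$. Therefore $N(t)=O(t^{-(K+1)})$ as $t\to\infty$.

\textbf{Step 3: Conclusion.} If $R(t_0)<K+1$ for some $t_0>0$, then Step 1 yields $N(t)\ge N(t_0)\big(\frac{1+t_0}{1+t}\big)^{R(t_0)}$ for $t\ge t_0$, contradicting Step 2. Thus $R\ge K+1$ on $(0,\infty)$. Integrating from $s$ to $t$, using $N(s)\le\|r\|^2$ and letting $s\to0$ proves the claim.
\end{proof}

Fix $K\ge8$ and $r\perp\Pi_K$ with $\|r\|=1$. Put $t_i:=i/K$, so that
\begin{equation}\label{eq:weights}
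  (1+t_i)^{-K/2}\le(1+i/8)^{-4}.
\end{equation}
The Markov property gives $\E[r_{t_i}(Y_{t_i})\mid Y_{t_{i+1}}]=r_{t_{i+1}}(Y_{t_{i+1}})$. Moreover $\int r_tf_t\dd\nu_t\to0$ as $t\to\infty$ by Lemma~\ref{lma:decay}. Telescoping, we obtain
\begin{equation}\label{eq:telescope}
  \int rf\dd\nu=\sum_{i\ge0}\E\Big[r_{t_i}(Y_{t_i})\big(f_{t_i}(Y_{t_i})-f_{t_{i+1}}(Y_{t_{i+1}})\big)\Big].
\end{equation}
The distance from $f$ to $\Pi_K$ is the supremum of the left-hand side over all such $r$.

\begin{lemma}\label{lma:first}
If $f\in C^1$ is bounded with bounded gradient and $K\ge8$, then
\[
  \min_{P\in\Pi_K}\|f-P\|\le CK^{-1/2}\|\nabla f\|.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:poincare}, $\E(f(Y_0)-f_t(Y_t))^2\le t\|\nabla f\|^2$. Together with Lemma~\ref{lma:decay} and~\eqref{eq:weights}, this bounds the $i$-th term of~\eqref{eq:telescope} by $2(1+i/8)^{-4}\sqrt{(i+1)/K}\,\|\nabla f\|$. Now sum over $i$.
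\end{proof}

To gain a second order we apply this lemma to each term of~\eqref{eq:telescope}.

\begin{proof}[Proof of Theorem~\ref{thm:jackson}]
Now also $\nabla^2U\preceq\kappa I$. Given $Y_t=y$, the vector $Y_0-y$ has a density proportional to $e^{-U(y+z)-|z|^2/(2t)}$. Differentiating in $y$ gives
\[
  \nabla f_t(y)=\E[\nabla f(Y_0)\mid Y_t=y]-\Cov\big(f(Y_0),\nabla U(Y_0)\mid Y_t=y\big).
\]
For a unit vector $e$, the function $\langle e,\nabla U\rangle$ is $\kappa$-Lipschitz. By~\eqref{eq:poincare} and Cauchy--Schwarz, the covariance vector thus has norm at most $t\kappa\,\E[|\nabla f(Y_0)|^2\mid Y_t=y]^{1/2}$. In particular $\nabla f_t$ is bounded. Applying~\eqref{eq:poincare} also to the components of $\nabla f$, we find
\begin{equation}\label{eq:omega}
  \big(\E|\nabla f(Y_0)-\nabla f_t(Y_t)|^2\big)^{1/2}\le\omega(t):=\sqrt t\,\|\nabla^2f\|+t\kappa\|\nabla f\|.
\end{equation}

The $i$-th term of~\eqref{eq:telescope} equals $\int r_{t_i}F_i\dd\nu_{t_i}$, where $F_i(y):=f_{t_i}(y)-\E f_{t_{i+1}}(y+B_{1/K})$. Since
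\[
  \nabla F_i(Y_{t_i})=\E\big[\nabla f_{t_i}(Y_{t_i})-\nabla f_{t_{i+1}}(Y_{t_{i+1}})\mid Y_{t_i}\big],
\]
estimate~\eqref{eq:omega} gives $\|\nabla F_i\|_{L^2(\nu_{t_i})}\le2\omega(t_{i+1})$.

Gaussian convolution preserves $\Pi_K$, so $r_t$ is orthogonal to $\Pi_K$ in $L^2(\nu_t)$. We may therefore subtract any element of $\Pi_K$ from $F_i$. Lemma~\ref{lma:first} applies to $\nu_t$ after a dilation, at the cost of a factor $\sqrt{1+t}$. With Lemma~\ref{lma:decay} we conclude
\[
  \int rf\dd\nu\le\frac C{\sqrt K}\sum_{i\ge0}(1+t_i)^{-K/2}\,\omega(t_{i+1})
  \le\frac C{\sqrt K}\,\omega(1/K)\sum_{i\ge0}\frac{i+1}{(1+i/8)^4}.
\]
The last series converges, which proves the theorem.
\end{proof}

\subsection{Regularity of the conditionals (proof of Proposition~\ref{prop:approx})}\label{sec:regularity}

Write $\pi_j=e^{-V_j}$, and let $\E_x$ denote integration in $u$ against $p_j(u|x)$. Differentiation under the integral gives
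\begin{equation}\label{eq:marginal}
  \nabla V_{j-1}=\E_x\nabla_xV_j,\qquad \nabla^2V_{j-1}=\E_x\nabla_x^2V_j-\Cov_x(\nabla_xV_j).
\end{equation}
Hence the upper bound on the Hessian passes to marginals, as the lower bound does. So $\pi_j\in\cP_{j,\kappa}$ with $V_j\in C^2$ for every $j$.

\begin{lemma}\label{lma:regularity}
With $\beta:=\min\{a,a^2\}$ it holds
\[
  \sum_{j=2}^d\|\nabla_x\psi_j\|_j^2\le\frac{\beta d}4,\qquad\sum_{j=2}^d\|\nabla_x^2\psi_j\|_j^2\le2a^2d .
\]
\end{lemma}

\begin{proof}
Fix $j\ge2$. Let $W:=V_j-V_{j-1}$, so that $\psi_j=e^{-W/2}$, and let $w:=\nabla_xW$. Then
\begin{equation}\label{eq:derivatives}
  \nabla_x\psi_j=-\tfrac12w\,\psi_j,\qquad\nabla_x^2\psi_j=\big(-\tfrac12\nabla_x^2W+\tfrac14ww^\top\big)\psi_j .
\end{equation}
Split the Hessian into blocks corresponding to $x$ and $u$,
\[
  M:=\nabla^2V_j-I=\begin{pmatrix}H&b\\b^\top&e\end{pmatrix},\qquad0\preceq M\preceq aI .
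\]
The last diagonal entry of $M^2\preceq aM$ reads $|b|^2+e^2\le ae$. Hence $|b|^2/(1+e)\le\beta$. We have $\E_xw=0$ by~\eqref{eq:marginal}, $\partial_uw=b$ and $\partial_u^2W=1+e$. The Brascamp--Lieb inequality in $u$, applied to the components of $w$ and then to $|w|^2$, gives
\begin{equation}\label{eq:moments}
  \E_x|w|^2\le\beta,\qquad \E_x|w|^4\le\beta^2+4\,\E_x\frac{|w|^2|b|^2}{1+e}\le5\beta^2\le5a^2 .
\end{equation}
This proves the first claim.

Let $\Gamma:=\E_x[ww^\top]$, so that $|\Gamma|\le\tr\Gamma\le a$. By~\eqref{eq:marginal},
\[
  \nabla_x^2W=H-\E_xH+\Gamma,\qquad \E_xH=(\nabla^2V_{j-1}-I)+\Gamma .
\]
Both summands in the second identity are positive semidefinite, so $|\E_xH|\ge|\nabla^2V_{j-1}-I|$. With $s_j:=\int|\nabla^2V_j-I|^2\dd\pi_j$ and expectations under $\pi_j$, we obtain
\[
  \E|\nabla_x^2W|^2=\E|H|^2-\E|\E_xH|^2+\E|\Gamma|^2\le s_j-s_{j-1}+a^2 .
\]
The sum over $j$ telescopes and is at most $s_d+a^2d\le2a^2d$. By~\eqref{eq:derivatives} we have $\|\nabla_x^2\psi_j\|_j^2\le\frac12\E|\nabla_x^2W|^2+\frac18\E|w|^4$, and the second claim follows from~\eqref{eq:moments}.
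\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Expand $\psi_j(x,u)=\sum_lf_{j,l}(x)h_l(u)$. Integration by parts gives $\|\partial_u\psi_j\|_j^2=\frac14\E\,\partial_u^2V_j\le\kappa/4$. The eigenvalue equation of the Hermite functions then yields
\[
  \sum_{l\ge J}\|f_{j,l}\|_{L^2(\pi_{j-1})}^2\le\frac{\|\partial_u\psi_j\|_j^2+\|u\psi_j\|_j^2}{2J+1}\le\frac{\kappa+\E X_j^2}J .
\]
For $j=1$ this is the whole error. For $j\ge2$, the functions $f_{j,l}$ and their first two derivatives are bounded by~\eqref{eq:derivatives} and~\eqref{eq:moments}. Apply Theorem~\ref{thm:jackson} to each $f_{j,l}$ with $l<J$. By Bessel's inequality and Lemma~\ref{lma:regularity}, the squared errors sum over $j$ and $l$ to at most
\[
  C\Big(\frac{a^2d}{K^2}+\frac{\kappa^2\beta d}{K^3}\Big).
\]
Finally, $\kappa^2\beta\le4a^2\max\{1,a\}\le4a^2K$.
\end{proof}

\subsection{Error of the convex fit (proof of Proposition~\ref{prop:fit})}\label{sec:fit}

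Write $\psi=\psi_j$ and $g=g_j=\theta^\top\Phi$. Put $A^*:=\theta\theta^\top$, so that $F_{A^*}=g^2$.

\textbf{Step 1: The second half of the sample.} By the choice of $\varphi$,
\[
  \tr A^*=\frac1n\sum_{i>n}\int g(x^i,u)^2\dd u .
\]
This has mean $\|g\|_j^2\le1$, so $A^*\in\cK$ with probability at least $1-\eta$.

Let $x$ be a fresh point with law $\pi_{j-1}$. Its leverage score among the $n+1$ points $x^{n+1},\dots,x^{2n},x$ is $|\varphi(x)|^2/(n+|\varphi(x)|^2)$. These scores are exchangeable and sum to at most $D_K$. Since $D_K/\eta\le n$, Markov's inequality gives $\E\,\pi_{j-1}(\Omega^c)\le2\eta$.

The squared Hellinger distance between two densities is at most $2$. Hence the set $\Omega^c$ and the event $A^*\notin\cK$ contribute at most $6\eta$ to the error. From now on we condition on the second half of the sample and assume $A^*\in\cK$.

\textbf{Step 2: A bounded test statistic.} For positive definite $A\in\cK$ define
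\[
  \Psi_A(x,u):=\mathbf 1_\Omega(x)\Big(\frac{|g|-\sqrt{F_A}}{|g|+\sqrt{F_A}}(x,u)-\frac{m_{A^*}(x)-m_A(x)}4\Big).
\]
Let $P_n$ be the empirical average over the first $n$ points, and $P$ the expectation under $\pi_j$. For $v\ge0$ we have
\[
  \log\frac{1+v^2}2\ge2\log\frac{1+v}2\ge2\,\frac{v-1}{v+1}.
\]
Taking $v=|g|/\sqrt{F_{\hat A}}$ and using the convexity of $\cK$ gives
\begin{equation}\label{eq:empirical}
  2P_n\Psi_{\hat A}\le\ell\big(\tfrac12(A^*+\hat A)\big)-\ell(\hat A)\le\eta .
\end{equation}
Next, for $s,y\ge0$ and $z>0$,
\begin{align*}
  s^2\frac{y-z}{y+z}-\frac{y^2-z^2}4
  &=\frac{(y-z)^2(3y+z)}{4(y+z)}+(s^2-y^2)\frac{y-z}{y+z}\\
  &\ge\frac{(y-z)^2}4-(s-y)^2-2|s-y||y-z|
  \ \ge\ \frac{(y-z)^2}8-9(s-y)^2 .
\end{align*}
Insert $s=\psi$, $y=|g|$, $z=\sqrt{F_A}$ and integrate. Since $|\psi-|g||\le|\psi-g|$,
\begin{equation}\label{eq:population}
  P\Psi_A\ge\tfrac18\big\|\mathbf 1_\Omega\big(|g|-\sqrt{F_A}\big)\big\|_j^2-9\|\psi-g\|_j^2 .
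\end{equation}

\textbf{Step 3: Uniform deviations.} The first fraction in $\Psi_A$ takes values in $[-1,1]$. It exceeds $t\in(-1,1)$ exactly where $(1-t)^2F_{A^*}-(1+t)^2F_A>0$. These functions lie in a linear space of dimension at most $(D_KJ)^2$, which bounds the VC dimension of their positivity sets. For a class of sets of VC dimension $v$ one has $\E\sup|P_n-P|\le C\sqrt{v/n}$~\cite{DL}. Integrating over $t$, the expected uniform deviation of the first part of $\Psi_A$ is at most $CD_KJ/\sqrt n\le C\eta$.

The deviation of the second part is at most $\eta^{-1}|(P_n-P)(\mathbf 1_\Omega\varphi\varphi^\top)|$. Its mean is at most $D_K/(\eta^2\sqrt n)\le\eta$. Combining these bounds with~\eqref{eq:empirical} and~\eqref{eq:population} gives
\[
  \E\big\|\mathbf 1_\Omega\big(\psi-\sqrt{F_{\hat A}}\big)\big\|_j^2\le C\big(\|\psi-g\|_j^2+\eta\big).
\]

\textbf{Step 4: Normalization.} For each $x$, the function $\psi(x,\cdot)$ is a unit vector in $L^2(\R)$. Normalizing $\sqrt{F_{\hat A}(x,\cdot)}$ therefore at most doubles its distance to $\psi(x,\cdot)$, as in~\cite{WZ}. This completes the proof.\qed

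\subsection{Total error and cost (proof of Theorem~\ref{thm:upper})}

For a large absolute integer $C_0\ge8$ choose
\[
  K:=C_0k,\qquad J:=\Big\lceil\frac{C_0^2(\kappa+2)d}{\eps^2}\Big\rceil,\qquad\eta:=\frac{\eps^2}{C_0^2d},\qquad n:=\big\lceil(D_KJ/\eta^3)^2\big\rceil .
\]
Since $D_K\le D_k^{C_0}$ and $d,\kappa\le D_k$, we have $2n+1\le(D_k/\eps)^C$.

\textbf{Error.} Mollifying $V$ preserves~\eqref{eq:class} and approximates $\pi$ in total variation. For fixed $n$ the risk is continuous in that distance, so we may assume $V\in C^2$. Given $X^0$, the centered points are independent samples from a translate of $\pi$, which again lies in $\cP_{d,\kappa}$. Its second moment has mean $\E|X^1-X^0|^2\le2d$, by the Brascamp--Lieb inequality. Propositions~\ref{prop:approx} and~\ref{prop:fit}, applied to this translate, yield
\[
  \E\sum_{j=1}^d\|\psi_j-\sqrt{q_j}\|_j^2\le C\Big(\frac{a^2d}{K^2}+\frac{(\kappa+2)d}J+d\eta\Big)\le\frac{C\eps^2}{C_0^2}.
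\]
Lemma~\ref{lma:chain} and Jensen's inequality give the error bound for large $C_0$.

\textbf{Cost.} Only Line~\ref{line:opt} of Algorithm~\ref{alg:cond} goes beyond linear algebra. Let $m\le D_KJ$ be the length of $\Phi$, and put $s:=\eta^3/(8D_K)$ and $\vartheta:=s/(\eta m)$. Replacing $A\in\cK$ by $(1-s)A+\vartheta I\in\cK$ lowers $\ell$ by at most $2s+sD_K/\eta^2\le\eta/2$. It thus suffices to maximize $\ell$ to accuracy $\eta/2$ over $\{A\in\cK:A\succeq\vartheta I\}$. On this convex set $\ell$ is concave with Lipschitz constant at most $1/\vartheta+\sqrt JD_K/\eta$. The set lies in a ball of radius $1/\eta$ and contains one of radius $c/(\eta m^{3/2})$. The ellipsoid method~\cite{GLS} therefore finds $\hat A$ in a number of operations polynomial in $n$.\qed

\begin{remark}
The components~\eqref{eq:KR} are explicit. They only involve the integrals $\int_{-\infty}^uh_lh_{l'}$, which are combinations of the Gaussian distribution function and polynomials times $e^{-u^2}$. As in~\cite{WZ}, evaluating $T$ amounts to inverting $d$ increasing scalar functions.
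\end{remark}

\section{Proof of the lower bound}\label{sec:lower}

Let $a\le1$, and suppose that an estimator $\hat\pi$ based on $n$ samples has risk at most $\eps\le\eps_0$ on $\cP_{d,\kappa}$. The class contains all measures $N(\theta,I)$, and their distance is comparable to $\min\{1,|\theta-\theta'|\}$. The classical lower bound for estimating a normal mean therefore gives
\begin{equation}\label{eq:gauss}
  n\ge cd/\eps^2 .
\end{equation}
For $d=1$ we have $D_k\le2+1/\eps$, and the theorem follows. Let $d\ge2$ from now on.

Since $(1+a/8)/(1-a/8)\le\kappa$, a dilation turns $\hat\pi$ into an estimator with risk at most $\eps$ for all measures proportional to $e^{-F}\gamma$ with $(a/8)$-Lipschitz gradient $\nabla F$. We construct a random $F$ of this kind.

\subsection{Random perturbations of the Gaussian potential}

With independent standard normal variables $\xi_\alpha$, let
\begin{equation}\label{eq:field}
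  G(x):=e^{-|x|^2/2}\sum_{\alpha\in\mathbb N_0^d}\xi_\alpha\frac{x^\alpha}{\sqrt{\alpha!}} .
\end{equation}
This is the smooth stationary Gaussian field with covariance $e^{-|x-y|^2/2}$. Its Hessian is unbounded on $\R^d$. At a typical point, however, the field can be touched from both sides by paraboloids of curvature $O(\sqrt d)$. The proof is in Appendix~\ref{app:field}.

\begin{lemma}\label{lma:field}
For every $x\in\R^d$ and $\Lambda\ge C$,
\[
  \PP\Big(\sup_{y\ne x}\frac{|G(y)-G(x)-\langle\nabla G(x),y-x\rangle|}{|y-x|^2}>\Lambda\sqrt d\Big)\le e^{-c\Lambda^2d}.
\]
\end{lemma}

For a large absolute constant $\Lambda\ge1$ set
\[
  \sigma:=10^6\eps,\qquad\tau:=\frac{a\sqrt d}{16\Lambda\sigma},\qquad g(x):=\sigma\,G\big(\sqrt{\tau/d}\,x\big).
\]
We take $\eps_0$ so small that $\sigma$ is below a small absolute constant. Define the closed set
\[
  \Omega_g:=\Big\{x:\ |g(y)-g(x)-\langle\nabla g(x),y-x\rangle|\le\tfrac a{16}|y-x|^2\ \text{ for all }y\in\R^d\Big\}.
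\]
By Lemma~\ref{lma:field}, $\PP(x\notin\Omega_g)\le e^{-c\Lambda^2d}$ for every $x$. Call $g$ \emph{regular} if
\begin{gather*}
  0\in\Omega_g,\qquad|g(0)|\le1,\qquad|\nabla g(0)|^2\le d,\\
  \gamma(\Omega_g^c)\le10^{-3}e^{-11d},\qquad\gamma(g>1)\le10^{-3},\qquad\int e^{-g}\dd\gamma\le20 .
\end{gather*}
We have $g(x)\sim N(0,\sigma^2)$ and $\E|\nabla g(0)|^2=\sigma^2\tau\le\sigma\sqrt d$. By Markov's inequality, $g$ is regular with probability at least $\frac12$ if $\Lambda$ is large and $\sigma$ is small.

\begin{lemma}\label{lma:extension}
If $g$ is regular, there is a function $F$ with $(a/8)$-Lipschitz gradient such that $F=g$ on $\Omega_g$. Moreover $Z:=\int e^{-F}\dd\gamma$ and $\pi_g:=Z^{-1}e^{-F}\gamma$ satisfy
\[
  e^{-6d}\le Z\le21,\qquad\int\Big(\frac{\mathrm d\pi_g}{\mathrm d\gamma}\Big)^2\dd\gamma\le e^{23d}.
\]
\end{lemma}

\begin{proof}
We use the extension theorem of Wells~\cite{Wells}; see also~\cite{LeGruyer}. It states that the values and gradients of $g$ on a closed set extend to a function on $\R^d$ with $L$-Lipschitz gradient if all points $x,y$ of the set satisfy
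\begin{equation}\label{eq:wells}
  g(y)\le g(x)+\tfrac12\langle\nabla g(x)+\nabla g(y),y-x\rangle+\frac L4|x-y|^2-\frac{|\nabla g(x)-\nabla g(y)|^2}{4L}.
\end{equation}
Let $L:=a/8$. For $x,y\in\Omega_g$ and every $z\in\R^d$,
\[
  g(y)+\langle\nabla g(y),z-y\rangle-\tfrac L2|z-y|^2\le g(z)\le g(x)+\langle\nabla g(x),z-x\rangle+\tfrac L2|z-x|^2 .
\]
The choice $z=\frac12(x+y)-\frac1{2L}(\nabla g(x)-\nabla g(y))$ gives~\eqref{eq:wells}. So $F$ exists.

As $0\in\Omega_g$, we have $|F(y)|\le1+\sqrt d\,|y|+|y|^2/16\le5d+|y|^2/8$. Hence $\int e^{-2F}\dd\gamma\le e^{11d}$, and $Z\ge e^{-6d}$ by Jensen's inequality. This gives the last assertion. Finally, Cauchy--Schwarz yields $Z\le\int e^{-g}\dd\gamma+(\gamma(\Omega_g^c)e^{11d})^{1/2}\le21$.
\end{proof}

\subsection{A small ball estimate}

For a measurable $w:\R^d\to(-\infty,\infty]$ let
\[
  \varrho(g,w):=\int\min\{|g-w|,\sigma\}\dd\gamma .
\]
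The next lemma shows that any fixed guess $w$ is close to $g$ only with very small probability.

\begin{lemma}\label{lma:smallball}
With $m:=\lfloor\tau/2\rfloor$, every fixed $w$ satisfies $\PP\big(\varrho(g,w)\le\sigma/120\big)\le\exp(-cD_m^{1/8})$.
\end{lemma}

\begin{proof}
Split $g=g^-+g^+$, where $g^+$ collects the terms of~\eqref{eq:field} of total degree at least $m$. The two parts are independent, and we condition on $g^-$. Let $P_i(x)$ be the probability that a Poisson variable with mean $\tau|x|^2/d$ equals $i$, and let $\phi$ be the angle between $x$ and $y$. Then
\[
  \E[g^+(x)g^+(y)]=\sigma^2\sum_{i\ge m}\sqrt{P_i(x)P_i(y)}\,\cos^i\phi .
\]
The modulus of this kernel is at most $\sigma^2|\cos\phi|^m$. For independent $x,y\sim\gamma$ and $d\ge2$,
\[
  \E\cos^{2m}\phi=\prod_{i=0}^{m-1}\frac{2i+1}{d+2i}\le\prod_{i=1}^m\Big(1+\frac d{4i}\Big)^{-1}\le\prod_{i=1}^m\Big(1+\frac di\Big)^{-1/4}=D_m^{-1/4}.
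\]
The covariance operator of $g^+$ on $L^2(\gamma)$ thus has Hilbert--Schmidt norm, and hence operator norm, at most $\sigma^2D_m^{-1/8}$.

If $|x|^2\ge d/2$, the Poisson mean is at least $m$. A Poisson variable with mean $m$ has median $m$, so $\Var g^+(x)\ge\sigma^2/2$. Consequently $\PP(|g(x)-w(x)|\le\sigma/2\mid g^-)\le1/\sqrt\pi$ for these $x$, where $\pi=3.14\ldots$ in this paragraph. The Paley--Zygmund inequality gives $\gamma(|x|^2\ge d/2)\ge1/12$. Therefore
\[
  \E[\varrho(g,w)\mid g^-]\ge\frac1{12}\cdot\frac\sigma2\Big(1-\frac1{\sqrt\pi}\Big)\ge\frac\sigma{60}.
\]
The functional $\varrho$ is $1$-Lipschitz in $g^+\in L^2(\gamma)$. Gaussian concentration bounds the probability in question by $\exp\big(-(\sigma/120)^2/(2\sigma^2D_m^{-1/8})\big)$.
\end{proof}

\subsection{Change of measure (proof of Theorem~\ref{thm:lower})}

Let $e^{-\hat w}$ be the density, with respect to $\gamma$, of the absolutely continuous part of $\hat\pi$. Let $\mathcal Z:=10^{-3}\sigma\,\mathbb Z\cap[-7d,7d]$, a set of at most $Cd/\eps$ points. For each $g$ consider the event
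\[
  \mathcal S_g:=\Big\{\min_{z\in\mathcal Z}\varrho(g,\hat w-z)\le\sigma/120\Big\}
\]
in the space of samples and of the internal randomness of the estimator.

Let $g$ be regular and draw the samples from $\pi_g$. With probability at least $\frac12$ we have $\TV(\pi_g,\hat\pi)\le2\eps$, and then
\[
  \int|Ze^{-\hat w}-e^{-F}|\dd\gamma\le4\eps Z\le84\eps .
\]
On $\Omega_g\cap\{g\le1\}$ the integrand equals $e^{-g}|e^{g-\hat w+\log Z}-1|$. This is at least $\frac16\min\{|g-\hat w+\log Z|,1\}$. The complement of that set has measure at most $2\cdot10^{-3}$, so
\[
  \varrho(g,\hat w-\log Z)\le504\eps+2\cdot10^{-3}\sigma\le3\cdot10^{-3}\sigma .
\]
Rounding $\log Z$ to $\mathcal Z$ shows that $\mathcal S_g$ occurs. Thus $\mathcal S_g$ has probability at least $\frac12$ under $\pi_g^{\otimes n}$. By Cauchy--Schwarz and Lemma~\ref{lma:extension}, it has probability at least $\frac14e^{-23dn}$ under $\gamma^{\otimes n}$.

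Now draw the samples from $\gamma$, independently of $g$. Then $\hat w$ is independent of $g$. Fubini's theorem, Lemma~\ref{lma:smallball} and a union bound over $\mathcal Z$ give
\[
  \tfrac18e^{-23dn}\le\frac{Cd}\eps\exp(-cD_m^{1/8}).
\]
With~\eqref{eq:gauss} we obtain $D_m^{1/8}\le C(dn+\log(d/\eps))\le Cn^2$. By the choice of $\tau$, we have $k\le C_1(m+1)$ for an absolute integer $C_1$. Hence $D_k\le(D_m(d+1))^{C_1}$, and another use of~\eqref{eq:gauss} yields $D_k/\eps\le(Cn)^C$. For small $\eps_0$, inequality~\eqref{eq:gauss} also gives $n\ge C$, so that $D_k/\eps\le n^{2C}$.\qed

\section{Conclusions}

We showed that well-conditioned log-concave distributions can be learned in $d^{O(\sqrt d)}$ samples and operations, and that $d^{\Omega(\sqrt d)}$ samples are necessary. Polynomial surrogates of the square-root conditional densities, together with their exact KR map, are thus optimal for this class up to a constant factor in the exponent.

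Some questions remain. We did not determine that constant factor. If $\kappa$ grows with $d$, the degree in our upper bound is of order $\kappa\sqrt d/\eps$, while the lower bound is the one for $\kappa=2$. Finally, we do not know whether convexity of $V$ can be replaced by a logarithmic Sobolev inequality.

\appendix
\section{Proof of Lemma~\ref{lma:chain}}\label{app:chain}

Let $X\sim\pi$ and $\zeta_j:=\sqrt{q_j/p_j}-1$, evaluated at $X$. Let $H_j^2$ be the squared $L^2(\R)$ distance between $\sqrt{p_j}$ and $\sqrt{q_j}$ given $X_1,\dots,X_{j-1}$, and put $\Sigma:=\sum_j\E H_j^2$. Conditionally on these coordinates, $\zeta_j$ has mean $-H_j^2/2$ and second moment $H_j^2$. Orthogonality of martingale differences gives
\[
  \E\Big|\sum_j\zeta_j\Big|\le\sqrt\Sigma+\Sigma/2,\qquad\E\sum_j\zeta_j^2=\Sigma .
\]
Let $R:=\prod_j(1+\zeta_j)$. If all $\zeta_j\ge-\frac12$, then $1-R\le-\log R\le-\sum_j\zeta_j+\sum_j\zeta_j^2$. Otherwise $1-R\le1\le4\sum_j\zeta_j^2$. Hence
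\[
  \TV(\pi,q)=\E(1-R^2)_+\le2\,\E(1-R)_+\le2\sqrt\Sigma+9\Sigma .
\]
This proves the claim for $\Sigma\le1$, and for $\Sigma>1$ it is trivial.\qed

\section{Proof of Lemma~\ref{lma:field}}\label{app:field}

By stationarity we may take $x=0$. Put $R(y):=(G(y)-G(0)-\langle\nabla G(0),y\rangle)/|y|^2$, and $H(z,v):=\langle\nabla^2G(z)v,v\rangle$ for unit vectors $v$. The spectral measure of $G$ is $\gamma$. Thus $\E H(z,v)^2=3$ and
\[
  \E\big(H(z,v)-H(z',v')\big)^2=\int\big|\langle\omega,v\rangle^2e^{\mathrm i\langle\omega,z\rangle}-\langle\omega,v'\rangle^2e^{\mathrm i\langle\omega,z'\rangle}\big|^2\dd\gamma(\omega)\le C\big(|z-z'|^2+|v-v'|^2\big).
\]
The Sudakov--Fernique comparison with a linear Gaussian process~\cite{AT} gives $\E\sup_{|z|\le1,\,v}|H(z,v)|\le C\sqrt d$. Taylor's formula
\[
  R(y)=\int_0^1(1-s)H(sy,y/|y|)\dd s
\]
shows that $\E R(y)^2\le\frac34$ for all $y\ne0$, and that $\E\sup_{0<|y|\le1}|R(y)|\le C\sqrt d$.

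Next, $\E(G(y)-G(y'))^2\le|y-y'|^2$. The same comparison gives $\E\sup_{|y|\le r}|G(y)-G(0)|\le2r\sqrt d$. Summing over dyadic shells and using $\E|\nabla G(0)|\le\sqrt d$, we find
\[
  \E\sup_{|y|\ge1}|R(y)|\le\sqrt d+\sum_{i\ge0}4^{-i}2^{i+2}\sqrt d\le9\sqrt d .
\]
Hence $\E\sup|R|\le C\sqrt d$. The Borell--TIS inequality~\cite{AT} states that $\PP(\sup|R|>\E\sup|R|+t)\le e^{-t^2/(2\sup\E R^2)}$, and the lemma follows.\qed

\begin{thebibliography}{99}\small
\bibitem{AT} R.~J. Adler and J.~E. Taylor. \emph{Random Fields and Geometry}. Springer, 2007.
\bibitem{BB} Y.~Baraud and L.~Birg\'e. Rho-estimators revisited: general theory and applications. \emph{Ann. Statist.} 46, 2018.
\bibitem{BK} P.~Bizeul and B.~Klartag. Entropy and learning of Lipschitz functions under log-concave measures. Preprint, 2025.
\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22, 1976.
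\bibitem{Chewi} S.~Chewi. \emph{Log-Concave Sampling}. Book draft.
\bibitem{CD} T.~Cui and S.~Dolgov. Deep composition of tensor-trains using squared inverse Rosenblatt transports. \emph{Found. Comput. Math.} 22, 2022.
\bibitem{CDZ} T.~Cui, S.~Dolgov and O.~Zahm. Self-reinforced polynomial approximation methods for concentrated probability densities. Preprint, 2023.
\bibitem{DL} L.~Devroye and G.~Lugosi. \emph{Combinatorial Methods in Density Estimation}. Springer, 2001.
\bibitem{DKS} I.~Diakonikolas, D.~M. Kane and A.~Stewart. Learning multivariate log-concave distributions. In \emph{COLT}, 2017.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{Jayram} T.~S. Jayram. Hellinger strikes back: a note on the multi-party information complexity of AND. In \emph{APPROX--RANDOM}, 2009.
\bibitem{KS} A.~K.~H. Kim and R.~J. Samworth. Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.} 44, 2016.
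\bibitem{KP} B.~Klartag and E.~Putterman. Spectral monotonicity under Gaussian convolution. \emph{Ann. Fac. Sci. Toulouse Math.} 32, 2023.
\bibitem{KOS} A.~R. Klivans, R.~O'Donnell and R.~A. Servedio. Learning geometric concepts via Gaussian surface area. In \emph{FOCS}, 2008.
\bibitem{KTZ} V.~Kontonis, C.~Tzamos and M.~Zampetakis. Efficient truncated statistics with unknown truncation. In \emph{FOCS}, 2019.
\bibitem{KDR} G.~Kur, Y.~Dagan and A.~Rakhlin. Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315, 2019.
\bibitem{LMV} J.~Lange, C.~Marcussen and A.~Vasilyan. Geometrically constrained learning I: agnostically learning adversarially robust classifiers. arXiv:2611.27852, 2026.
\bibitem{LeGruyer} E.~Le~Gruyer. Minimal Lipschitz extensions to differentiable functions defined on a Hilbert space. \emph{Geom. Funct. Anal.} 19, 2009.
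\bibitem{MBR} U.~Marteau-Ferey, F.~Bach and A.~Rudi. Non-parametric models for non-negative functions. In \emph{NeurIPS}, 2020.
\bibitem{OAS} K.~Oko, S.~Akiyama and T.~Suzuki. Diffusion models are minimax optimal distribution estimators. In \emph{ICML}, 2023.
\bibitem{OpenAI} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math, 2026.
\bibitem{WM} S.~Wang and Y.~Marzouk. On minimax density estimation via measure transport. arXiv:2207.10231, 2022.
\bibitem{Wells} J.~C. Wells. Differentiable functions on Banach spaces with Lipschitz derivatives. \emph{J. Differential Geom.} 8, 1973.
\bibitem{WZ} J.~Westermann and J.~Zech. Measure transport via polynomial density surrogates. arXiv:2311.04172, 2023.
\bibitem{WWY} A.~Wibisono, Y.~Wu and K.~Y. Yang. Optimal score estimation via empirical Bayes smoothing. In \emph{COLT}, 2024.
\bibitem{ZZCS} B.~Zanger, O.~Zahm, T.~Cui and M.~Schreiber. Sequential transport maps using SoS density estimation and $\alpha$-divergences. Preprint, 2024.
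\end{thebibliography}
\end{document}
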